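\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ppa}{\textup{\textsf{PPA}}\xspace}
\newcommand{\ppap}{\textup{\textsf{PPA}-$p$}\xspace}
\newcommand{\ppad}{\textup{\textsf{PPAD}}\xspace}
\newcommand{\pls}{\textup{\textsf{PLS}}\xspace}
\newcommand{\radon}{\textup{\textsc{Colored-Radon}}\xspace}
\newcommand{\tver}{\textup{$p$-\textsc{Colored-Tverberg}}\xspace}
\newcommand{\tucker}{\textup{$p$-\textsc{Polygon-Tucker}}\xspace}
\DeclareMathOperator{\med}{med}
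\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\heading}[1]{\par\medskip\noindent{\bf #1}}

\title{Colored Tverberg is PPA-$p$-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of finding the partitions promised by two colored versions of Tverberg's theorem. For every odd prime $p$, finding a partition into $p$ parts as in the optimal colored Tverberg theorem of Blagojevi\'c, Matschke and Ziegler is \ppap-complete. For two parts, finding two disjoint rainbow simplices that intersect, given $n$ triples of points in $\R^{2n-2}$, is \ppa-complete. Both results hold for points in general position. Tverberg's theorem without colors gives a problem in $\ppad\cap\pls$, so the colored problems cannot be reduced to the uncolored one unless these classes collapse.
\end{abstract}

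\section{Introduction}

\emph{Tverberg-type problems} ask us to split a finite point set into parts whose convex hulls have a common point \cite{BS18,DGMM19}. The basic result is Tverberg's theorem \cite{T66}, which says that any $(r-1)(d+1)+1$ points in $\R^d$ can be split into $r$ such parts. In the \emph{colored} versions, no part may contain two points of the same color. These were introduced by B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL90} in order to count halving planes, and were developed in \cite{BL92,ZV92,VZ94}. This paper is about how hard it is to find the parts.

The sharpest existence result is the \emph{optimal colored Tverberg theorem} \cite{BMZ15}. If $r=p$ is prime, then Tverberg's conclusion survives under any coloring in which each color is used at most $p-1$ times. For example, take $d+1$ pairs of points in $\R^d$ and one more point. These have a Tverberg partition into three parts that separates every pair.

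For $p=2$ this theorem is just Radon's lemma. The colored theorem for two parts that we consider is instead due to van Kampen \cite{vK32}, and is the first case of the family of colored Tverberg theorems in \cite{VZ94}. Given $n$ triples of points in $\R^{2n-2}$, there are two disjoint sets, each with at most one point from every triple, whose convex hulls meet. For $n=2$ it says that a straight-line drawing of $K_{3,3}$ has a crossing.

Although these statements concern only convex hulls, their known proofs are topological. Even the geometric proof in \cite{MTW12} is a degree argument modulo $p$. In contrast, Sarkaria \cite{S92} showed that the uncolored theorem follows from the colorful Carath\'eodory theorem, which has a short proof by minimizing a distance. Whether the colored theorems have proofs of this kind is a recurring question; see \cite{BS18,MTW12}.

\heading{Computational complexity of Tverberg-type problems.}
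Total search problems give a way to make that question precise. Meunier, Mulzer, Sarrabezolles and Stein \cite{MMSS17} placed the colorful Carath\'eodory problem, and with it Tverberg's problem, in $\ppad\cap\pls$. To our knowledge, no hardness result for finding a colored Tverberg partition was known, and neither was the class to which the problem belongs.

The classes that turn out to be relevant are Papadimitriou's classes \ppap \cite{P94}, which capture counting modulo a prime $p$. The class $\ppa=\ppa\text{-}2$ has geometric complete problems, such as ham sandwich \cite{FG19} and pizza sharing \cite{DFM,S21}. For odd $p$, the complete problems in the literature are an algebraic problem derived from the Chevalley--Warning theorem \cite{GKSZ20}, and problems with circuits in their input, including versions of Tucker's lemma \cite{H21,FHSZ21}.

\heading{Our contribution.}
We show that \tver, the search problem of the optimal colored Tverberg theorem, is \ppap-complete for every odd prime $p$. We also show that \radon, the search problem of van Kampen's theorem, is \ppa-complete. The dimension is part of the input. Table~\ref{tbl} summarizes the results. As far as we know, \tver is the first problem about point sets shown to be complete for \ppap with $p$ odd.

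It follows that no polynomial-time reduction in the style of Sarkaria can derive the colored theorems from the colorful Carath\'eodory theorem, unless $\ppap\subseteq\ppad\cap\pls$. Likewise, the problems for different primes do not reduce to each other unless one of the classes contains the other. All of these containments fail relative to oracles \cite{GKSZ20,H21}.

One step of our reduction for two parts follows the method by which Deligkas, Fearnley and Melissourgos \cite{DFM} proved that pizza sharing is hard. They lay an instance out along a curve that each cut can meet only a few times: a parabola for straight cuts, and the diagonal for axis-parallel cuts. We use the first layout, with the moment curve, for two parts. The second resembles the sampling we use to control rounding errors for $p$ parts. Both have earlier relatives, in \cite{FG19} and in \cite{DGP09,CDT09,FGHS23} respectively.

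Two further ideas are needed. The first is that \emph{a color class is a gate}. The rule that its points go to different parts forces their weights to compute a nonlinear function, and each coordinate of $\R^d$ imposes a linear equation between gates. The second deals with symmetry. The parts have no cyclic order, so our gates commute with all $p!$ permutations of the parts, whereas \ppap is about a symmetry of order $p$. We recover the factor $p$ by placing the boundary of the hard instance at points whose orbits have size exactly $p$.

\heading{Further related work.}
Filos-Ratsikas, Hollender, Sotiraki and Zampetakis \cite{FHSZ21} proved that necklace splitting with $p$ thieves is in \ppap. They also proved completeness of the planar problem from which we reduce. Schnider \cite{S21} used a parabola, and a deformation argument for membership, to classify discrete pizza sharing. Our membership proof is a pivoting form of the degree proofs in \cite{VZ11,MTW12}.

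\begin{table}[h]
\centering
\begin{tabular}{lcccc}
\hline
Problem & Parts & Points per color & Complexity & Reference\\ \hline
Tverberg & any & $1$ & in $\ppad\cap\pls$ & \cite{MMSS17}\\
\radon & $2$ & $3$ & \ppa-complete & Theorems \ref{thm:radon-hard}, \ref{thm:radon-in}\\
\tver & odd prime $p$ & $\le p-1$ & \ppap-complete & Theorems \ref{thm:hard}, \ref{thm:in}\\ \hline
\end{tabular}
\caption{The complexity of finding Tverberg partitions.}
\label{tbl}
\end{table}

\section{Preliminaries}

\heading{Colored partitions.}
A set of colored points is \emph{rainbow} if it has at most one point of each color. Points may coincide; see Remark~\ref{rem:general}. Throughout, $p$ is a fixed odd prime and $[p]=\{1,\dots,p\}$.

\begin{mdframed}
\begin{definition}
The problem \radon is the following.
\begin{itemize}
\item \textbf{Input:} $n$ color classes, each with three points of $\Q^{2n-2}$.
\item \textbf{Output:} Two disjoint rainbow sets whose convex hulls intersect.
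\end{itemize}
\end{definition}
\end{mdframed}

\begin{mdframed}
\begin{definition}
The problem \tver is the following.
\begin{itemize}
\item \textbf{Input:} $d+1$ color classes, each with $p-1$ points of $\Q^d$, and one further point with a color of its own.
\item \textbf{Output:} A partition of the points into $p$ rainbow sets whose convex hulls have a common point.
\end{itemize}
\end{definition}
\end{mdframed}

\heading{Labels and weights.}
We describe a partition by a \emph{labeling} $\pi$ of the points by $[p]$. Let $V=\R^p/\R(1,\dots,1)$, and let $e_1,\dots,e_p\in V$ be the images of the unit vectors. We use the norm $\|y\|=\max_i y_i-\min_i y_i$ on $V$, and the maximum of these norms on $V^N$. As in \cite{S92}, the convex hulls of the parts have a common point if and only if there are weights $\lambda_a\ge0$, not all zero, with
\begin{equation}\label{eq:sarkaria}
\sum_a \lambda_a\,(a,1)\otimes e_{\pi(a)}=0\qquad\text{in }\R^{d+1}\otimes V .
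\end{equation}
Indeed, \eqref{eq:sarkaria} says that the $p$ vectors $\sum_{\pi(a)=i}\lambda_a(a,1)$ are equal. Given a solution $\pi$, rational weights can be found by linear programming.

\begin{remark}\label{rem:general}
\upshape
(a) The general form of the theorem allows $(p-1)(d+1)+1$ points in any $c$ classes of size at most $p-1$. It reduces to \tver by a construction from \cite{BMZ15}. Add $c-d-1$ dimensions, with $p-1$ new points at each new unit vector. Use these points to fill every class to size $p-1$ and to form one singleton class. For each new dimension some part contains none of its $p-1$ points, so the new points have weight zero.

(b) Hardness carries over to distinct points in general position. If a choice of parts is not a solution, then the convex hull of the corresponding vectors in \eqref{eq:sarkaria} is at distance at least $2^{-\mathrm{poly}}$ from the origin. So we may add $\eta\,(j,j^2,\dots,j^d)$ to the $j$-th point, for a small $\eta=2^{-\mathrm{poly}}$, without creating solutions. The same applies to \radon.
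\end{remark}

\heading{Necklace splitting.}
The input is a row of beads in $n$ colors, with an even number of each color. The task is to make at most $n$ cuts and give the pieces to two thieves so that each receives half of every color. This problem is \ppa-complete \cite{FG19}.

\heading{Polygon Tucker.}
Let $\omega=e^{2\pi\ii/p}$, and take a regular $p$-gon centered at $0\in\C$. Join the center to the corners, and subdivide each of the $p$ triangles into $4^m$ congruent triangles. An instance of \tucker is a Boolean circuit that gives each vertex $v$ a value $\chi(v)\in\Z_p$, with $\chi(\omega v)=\chi(v)+1$ on the boundary. The task is to find a small triangle whose values are not contained in any set $\{i,i+1\}$. This problem is \ppap-complete \cite{FHSZ21}. A violation of the boundary condition also counts as a solution, so we can overwrite the boundary values and assume that the condition holds.

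\heading{Complexity classes.}
For membership we use two facts. First, finding $v\in S^n$ with $F(v)=F(-v)$ is in \ppa when $F:S^n\to\R^n$ is given by a circuit of linear, $\min$ and $\max$ gates and $S^n$ is the $\ell_1$-sphere \cite{DFMS21}. Second, consider a directed graph of bounded degree, given by circuits that list successors and predecessors. Call a vertex \emph{imbalanced} if its in-degree and out-degree differ modulo $p$. Given one imbalanced vertex, finding another is in \ppap \cite{H21}.

\section{Hardness results}

We begin with two parts, where the correspondence between color classes and gates is easiest to see (Theorem~\ref{thm:radon-hard}). We then treat $p$ parts (Theorem~\ref{thm:hard}).

\subsection{Hardness of \radon}

\heading{The reduction.}
We put a necklace on the moment curve, write the fairness conditions as a circuit of three-input median gates, and turn each gate into a color class.

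\begin{claim}\label{clm:median}
For odd $M$, a circuit of three-input median gates that computes the median of $x_1,\dots,x_M\in\R$ can be built in time polynomial in $M$.
\end{claim}

\begin{proof}
Assume $M\ge3$. For $2\le j\le M$, distinct $i,i'\le j$, and $0\le a\le j$, let $T(j;i,i',a)$ be the median of the list consisting of $a$ copies of $x_i$, $j-a$ copies of $x_{i'}$, and $x_{j+1},\dots,x_M$. We want $T(2;1,2,1)$. For $j=M$ the value is whichever of $x_i,x_{i'}$ has more copies.

For $j<M$, consider the three substitutions $x_i\leftarrow x_{i'}$, $x_{i'}\leftarrow x_{j+1}$ and $x_{j+1}\leftarrow x_i$. Each turns $T(j;i,i',a)$ into an expression $T(j+1;\cdot)$, and we claim that $T(j;i,i',a)$ is the median of the three results. Medians commute with thresholding, so it suffices to check this for inputs in $\{0,1\}$. Two of the three variables are then equal, so one substitution changes nothing. The other two either change nothing or move in opposite directions. The claim follows by monotonicity, and there are $O(M^4)$ expressions.
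\end{proof}

A \emph{median system} consists of $n$ equations $\med(\ell_{i1}(v),\ell_{i2}(v),\ell_{i3}(v))=0$, where the $\ell_{ij}$ are rational linear forms in $v\in\R^{n+1}$.

\begin{lemma}\label{lem:gale}
Finding a nonzero solution of a median system reduces in polynomial time to \radon.
\end{lemma}

\begin{proof}
Add a variable $y$ and the equation $\med(y,y,-2y-\sum_{i,j}\ell_{ij}(v))=0$, which just says $y=0$. There are now $N=n+1$ equations in $N+1$ variables, and the $3N$ forms sum to zero. They define a linear map $\R^{N+1}\to\R^{3N}$. A nonzero vector in its kernel is a solution, so assume that it is injective, with image $\Lambda$.

The space $\Lambda^\perp$ has dimension $2N-1$ and contains $(1,\dots,1)$. Write a basis as the rows of a matrix, with $(1,\dots,1)$ last. The columns have the form $(a,1)$, which gives $3N$ points $a\in\Q^{2N-2}$ whose space of affine dependencies is $\Lambda$. Color them by the equation they come from.

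Two disjoint rainbow sets with intersecting hulls give a nonzero element of $\Lambda$ with at most one positive and at most one negative entry in each triple. Every triple of this element has median zero, so its preimage solves the system.
\end{proof}

Now take a necklace with beads at positions $1,2,3,\dots$, having $2a_i\geq 2$ beads of color $i\in[n]$. Set aside one bead of each color. An affine function on $\R^n$, restricted to the moment curve, is a polynomial $q(\tau)=\sum_{l=0}^n c_l\tau^l$. We require that, for every $i$, the median of $q$ over the remaining $2a_i-1$ beads of color $i$ is zero.

This is a median system. Apply Claim~\ref{clm:median} to each color. For a gate with inputs $x,x',x''$, introduce a variable $y$ and the equation $\med(x-y,x'-y,x''-y)=0$. For each of the $n$ outputs $o$, add the equation $\med(o,o,o)=0$. Counting the coefficients $c_l$, there is one more variable than there are equations.

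\begin{lemma}
A nonzero solution of this system gives a fair split of the necklace with $n$ cuts.
\end{lemma}

\begin{proof}
The gate variables are determined by $q$, so $q\ne0$. Every color has a remaining bead at which $q$ vanishes. Since $\deg q\le n$, these $n$ beads are all the roots of $q$, and each root is simple. Thus $q$ is positive on $a_i-1$ of the remaining beads of color $i$, and negative on $a_i-1$ of them.

Give each bead that is not a root to a thief according to the sign of $q$. Give the root of color $i$ to the thief who did not get the bead of color $i$ that was set aside. The split is fair. It needs one cut per root, placed just before or just after that root.
\end{proof}

Together with Lemma~\ref{lem:gale}, this proves the main result of this subsection.

\begin{theorem}\label{thm:radon-hard}
\radon is \ppa-hard, even for points in general position.
\end{theorem}

\subsection{Hardness of \tver}

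\heading{The reduction.}
We reduce from \tucker in three steps. We first show that color classes can enforce any equation computed by a certain kind of circuit over $V$. We then turn the Tucker instance into a fixed point problem on $V^4$. Finally, we approximate that problem by such a circuit.

\heading{From circuits to points.}
For $y\in V$ and $i\in[p]$, define
\[
\gap_i(y)=y_i-\max_{j\ne i}y_j,\qquad \varphi(y)=\sum_{i}\max\{\gap_i(y),0\}\,e_i .
\]
At most one term of $\varphi(y)$ is nonzero. Since $p\ge3$, for every $\sigma\in\R$ we have
\begin{equation}\label{eq:relu}
\gap_i(\sigma e_i)=\sigma,\qquad \varphi(\sigma e_i)=\max\{\sigma,0\}\,e_i .
\end{equation}
Each $\gap_i$ is $1$-Lipschitz, and so is $\varphi$. For the latter, the only case to check is $\varphi(y)=ae_i$ and $\varphi(y')=be_j$ with $i\ne j$ and $a,b>0$. Then the difference between coordinates $i$ and $j$ changes by at least $a+b$.

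A \emph{$\varphi$-circuit} has inputs $z=(z_1,\dots,z_N)\in V^N$ and $t\ge0$. Its wires are $y_1,\dots,y_n\in V$, where $y_l=z_l$ for $l\le N$. Every later wire is a rational linear combination of $te_1,\dots,te_p$ and of the vectors $y_m,\varphi(y_m)$ for earlier wires $m$. The output $\Psi(z,t)\in V^N$ is a list of $N$ wires. We call $te_1,\dots,te_p$ the \emph{frame}.

\begin{lemma}\label{lem:points}
Given a $\varphi$-circuit $\Psi$, we can build in polynomial time an instance of \tver such that every solution yields, in polynomial time, a pair $(z,t)\ne(0,0)$ with $z=\Psi(z,t)$.
\end{lemma}

\begin{proof}
The conditions $z=\Psi(z,t)$, together with the definitions of the wires $y_{N+1},\dots,y_n$, form $n$ equations
\begin{equation}\label{eq:wires}
\sum_{m=1}^n\bigl(\alpha_{lm}\,y_m+\beta_{lm}\,\varphi(y_m)\bigr)+\sum_{s=1}^p\gamma_{ls}\,te_s=0,\qquad l\in[n].
\end{equation}
We work in dimension $d=n+1$, with coordinates $0,1,\dots,n$, and use these points.
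\begin{itemize}
\item For $s\in[p]$, a point $b_s=(1,\gamma_{1s},\dots,\gamma_{ns})$. The points $b_1,\dots,b_{p-1}$ form a class, and $b_p$ is the singleton.
\item For each wire $m$, a class made of one point $a_m=(0,\alpha_{1m}+\beta_{1m},\dots,\alpha_{nm}+\beta_{nm})$ and $p-2$ copies of the point $(0,-\alpha_{1m},\dots,-\alpha_{nm})$.
\item A class made of $p-1$ copies of the origin.
\end{itemize}
There are $n+2=d+1$ classes of size $p-1$, as required. Let $\pi$ be a solution, with weights $\lambda$ as in \eqref{eq:sarkaria}.

Coordinate $0$ of \eqref{eq:sarkaria} says $\sum_s\lambda_{b_s}e_{\pi(b_s)}=0$. The points $b_1,\dots,b_{p-1}$ miss exactly one label. If $b_p$ has that label, then all $\lambda_{b_s}$ are equal, and otherwise they are all zero. So, after renaming the labels, $\lambda_{b_s}e_{\pi(b_s)}=te_s$ for all $s$ and some $t\ge0$.

For wire $m$, define
\[
y_m=\lambda_{a_m}e_{\pi(a_m)}-\sum_{a}\lambda_ae_{\pi(a)},
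\]
where $a$ runs over the other $p-2$ points of its class. The labels in a class are distinct. Hence $y_m$ has a representative with one coordinate $\lambda_{a_m}\ge0$, one coordinate $0$ at the missing label, and all other coordinates at most $0$. It follows that $\varphi(y_m)=\lambda_{a_m}e_{\pi(a_m)}$, and that $y_m=0$ only if the whole class has weight zero. Coordinate $l$ of \eqref{eq:sarkaria} is now exactly equation $l$ of \eqref{eq:wires}. Thus $z=(y_1,\dots,y_N)$ satisfies $z=\Psi(z,t)$.

If $(z,t)=(0,0)$, then all wires are zero, and only the copies of the origin have positive weight. There are $p-1$ of them, so some part has total weight zero. This contradicts \eqref{eq:sarkaria}.
\end{proof}

\heading{A fixed point problem.}
When $t>0$, the frame lets a circuit tell the labels apart. When $t=0$, the circuit commutes with every permutation of the labels. We therefore put the interior of the Tucker instance where $t>0$, and stretch the $p$ sides of its boundary into $p$ \emph{arms} that reach $t=0$. Arm $r$ will use only multiples of $e_r$, so any permutation of the labels just exchanges identical arms.

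Fix an instance of \tucker. We call a map that depends on the instance \emph{tame} if it has Lipschitz constant $2^{\mathrm{poly}}$ and can be evaluated at rational points, to any requested number of bits, in polynomial time. \emph{Homogeneous} means positively homogeneous of degree one. We write $[\sigma]_a^b$ for $\sigma$ truncated to the interval $[a,b]$.

Place a corner of the polygon at $\zeta=e^{\pi\ii/p}$. Map each vertex $v$ to $c\,\omega^{\chi(v)}$, where $|c|=1$ is chosen so that $\zeta\mapsto\zeta$. Extend linearly over the triangles, and identify the polygon radially with the unit disk. We obtain a tame map $g$ from the disk to itself, with $g(\zeta)=\zeta$ and $g(\omega x)=\omega g(x)$ for $|x|=1$. On a triangle that is not a solution, $|g|\ge\cos(\pi/p)\ge1/2$. So it suffices to locate a point with $|g|\le1/4$, up to exponentially small error.

Write each nonzero $x\in\C$ as $|x|e^{\ii\theta}\omega^r$ with $|\theta|\le\pi/p$. Let $S$ be the closed sector $\{|\arg x|\le\pi/(2p)\}$, and put
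\[
M=\{|x|\le3\}\cup\bigcup_r\omega^rS,\qquad \delta=\frac1{2p}.
\]

\begin{claim}\label{clm:planar}
There are a tame map $f:\C\to M$ and a tame homogeneous map $f_0:\C\to\C$ with these properties.
\begin{enumerate}
\item[(i)] $f(x)=f_0(x)$ for $|x|\ge3$, and $|f(x)|\le2\max\{1,|x|\}$ for all $x$.
\item[(ii)] $f_0(\omega x)=\omega f_0(x)$ and $f_0(S)\subseteq S$.
\item[(iii)] From any $x$ with $|x-f(x)|\le\frac\delta4\max\{1,|x|\}$ we can compute a solution of the Tucker instance.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\gamma(\theta)=e^{-\ii\theta}g(e^{\ii\theta})$, so that $|\gamma|\le1$ and $\gamma(\pm\pi/p)=1$. Extend $g$ to the plane by setting $G(x)=g(x)$ for $|x|\le1$, and
\[
G(x)=x\,\gamma\Bigl(\bigl[\min\{4,3|x|-2\}\cdot\theta\bigr]_{-\pi/p}^{\pi/p}\Bigr)\qquad\text{for }|x|\ge1 .
\]
The two formulas agree on the unit circle by the symmetry of $g$. For every $x$ we can compute a point $x'$ of the disk with $|G(x)|=\max\{1,|x|\}\,|g(x')|$. Outside the set $M_0=\{|x|\le2\}\cup\{|\theta|\le\pi/(4p)\}$ we have $G(x)=x$. Define
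\[
\beta(x)=\max\Bigl\{\bigl[3-|x|\bigr]_0^1,\ \bigl[2-4p|\theta|/\pi\bigr]_0^1\Bigr\},\qquad f(x)=\beta(x)\bigl(x-\delta G(x)\bigr).
\]
Then $\beta=1$ on $M_0$ and $\beta=0$ outside $M$. The map $f$ is tame and satisfies the bound in (i).

If $|x|\le2$, then $|f(x)|\le3$. If $x\in M_0$ and $|x|\ge2$, then the arguments of $f(x)$ and $x$ differ by at most $\arcsin\delta\le\pi/(4p)$, so both lie in the same sector $\omega^rS$. If $x\notin M_0$, then $f(x)=\beta(x)(1-\delta)x$. In all cases $f(x)\in M$. For $|x|\ge3$, the ratio $f(x)/x$ depends only on $\theta$. This defines $f_0$ and proves (i) and (ii).

For (iii), a point $x\notin M_0$ has $|x-f(x)|\ge\delta|x|$ and $|x|>2$. So the given point lies in $M_0$. There $x-f(x)=\delta G(x)$, and hence $|g(x')|\le1/4$.
\end{proof}

For $t>0$ put $f_t(x)=tf(x/t)$ and $M_t=tM$, and let $M_{t}=\bigcup_r\omega^rS$ when $t=0$. By (i), the map $(x,t)\mapsto f_t(x)$ is tame and homogeneous on $\C\times\R_{\ge0}$. It takes values in $M_t$.

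We next embed $M_t$ in $V^4$. For $s\in\C$, write $s\otimes e_r$ for the pair $(\operatorname{Re}s\cdot e_r,\operatorname{Im}s\cdot e_r)\in V^2$. Let $P_t$ be the nearest-point projection of $\C$ onto the disk of radius $3t$. For $x\in M_t$, the difference $x-P_t(x)$ lies in some $\omega^rS$ with $r\in[p]$, and we set
\[
\iota_t(x)=\bigl(\omega^{-r}(x-P_t(x))\otimes e_r,\ P_t(x)\otimes e_p\bigr)\in V^4 .
\]
In the other direction, given $z\in V^4$, write $\varphi(z_1)=ue_r$ with $u\geq0$. Let $\kappa=\tan(\pi/(2p))$, and set
\[
s(z)=u+\ii\,\bigl[\gap_r(z_2)\bigr]_{-\kappa u}^{\kappa u}\in S,\qquad
\rho_t(z)=\omega^r s(z)+P_t\bigl(\gap_p(z_3)+\ii\gap_p(z_4)\bigr).
\]
In both definitions $r$ is ambiguous only when the term that contains it is zero. By \eqref{eq:relu}, $\rho_t(\iota_t(x))=x$ for all $x\in M_t$. Finally, define
\[
\Phi(z,t)=\iota_t\bigl(f_t(\rho_t(z))\bigr).
\]
Both $\iota$ and $\rho$ are continuous. Their domains are covered by finitely many closed convex cones, on each of which they are Lipschitz jointly with $t$, with a constant that depends only on $p$. So $\Phi$ is tame and homogeneous. By Claim~\ref{clm:planar}(ii),
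\begin{equation}\label{eq:far}
\Phi(z,0)=\bigl(f_0(s(z))\otimes e_r,\ 0,\ 0\bigr).
\end{equation}
The powers of $\omega$ have canceled, so this formula does not use the cyclic order of the labels. From now on we write $\nu=\|z\|+t$.

\begin{lemma}\label{lem:decode}
There is a constant $\eps_0>0$, depending only on $p$, such that any $(z,t)\ne(0,0)$ with $\|z-\Phi(z,t)\|\le\eps_0\nu$ yields a solution of the Tucker instance in polynomial time.
\end{lemma}

\begin{proof}
Let $x=\rho_t(z)$ and $\mu=\max\{|x|,t\}$. For a constant $C$ depending only on $p$, the map $\rho_t$ is $C$-Lipschitz and $\|\Phi(z,t)\|\le C\mu$. Hence $\nu\le(C+1)\mu+\eps_0\nu$. For $\eps_0\le1/2$ this gives $\nu\le2(C+1)\mu$, and in particular $\mu>0$. Since $\rho_t(\Phi(z,t))=f_t(x)$, for small enough $\eps_0$ we get
\[
|x-f_t(x)|\le C\eps_0\nu\le2C(C+1)\eps_0\,\mu\le\delta\mu/4 .
\]
If $t>0$, apply Claim~\ref{clm:planar}(iii) to $x/t$. If $t=0$, apply it to $3x/|x|$.
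\end{proof}

\heading{Approximating the map by a circuit.}
A \emph{linear circuit} works over $\R$, with rational constants, rational linear combinations, and gates $\sigma\mapsto\max\{\sigma,0\}$. The following lemma is essentially known \cite{FGHS23}. Appendix~\ref{app} proves it by placing samples on a diagonal.

\begin{lemma}\label{lem:sample}
Fix $k$. Given a tame map $h:\R^k\to\R$ and rationals $K,\eps>0$ in binary, we can build in polynomial time a linear circuit $\tilde h$ with $|\tilde h-h|\le\eps$ on $[-K,K]^k$.
\end{lemma}

A $\varphi$-circuit can imitate a linear circuit along a single label, provided that some wire supplies the constant $1$. That wire may be very small compared with the data, and the next claim allows for this.

\begin{claim}\label{clm:reference}
Fix $k$. Let $h:\R^k\times\R_{\ge0}\to\R$ be tame, homogeneous and $L$-Lipschitz in the maximum norm, with $h(\sigma,0)=0$. Let $0<\eps\le1$ and $K=(4L+3)/\eps$. Suppose that a $\varphi$-circuit has
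\begin{itemize}
\item a wire equal to $ue_i$, where $0\le u\le\nu$; and
\item wires that equal $\sigma_1e_i,\dots,\sigma_ke_i$ whenever $\nu\le Ku$, where $|\sigma_j|\le\nu$.
\end{itemize}
Here $u$, $i$ and $\sigma$ are functions of the input. Then we can add polynomially many wires so that, on every input, the last one is within $\eps\nu$ of $h(\sigma,u)e_i$.
\end{claim}

\begin{proof}
Take $\tilde h$ from Lemma~\ref{lem:sample} for $h(\cdot,1)$. Replace its inputs by the given wires, each constant $c$ by $c\,ue_i$, and each nonlinear gate by $\varphi$. Call the resulting wire $Y$. With $R=(L+1)ue_i$, the last wire is
\[
Y'=\varphi(Y+R)-\varphi(Y-R)-R .
\]
Note that $|h(\sigma,u)|\le Lu$. If $\nu=0$, then all wires are zero.

Suppose that $0<\nu\le Ku$. By \eqref{eq:relu}, $Y=u\tilde h(\sigma/u)e_i$. Its coefficient is within $\eps u$ of $h(\sigma,u)$, and so has absolute value at most $(L+1)u$. Hence $Y'=Y$, and the error is at most $\eps\nu$.

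Suppose that $\nu>Ku$. Whatever $Y$ is, $\|Y'\|\le3\|R\|$, because $\varphi$ is $1$-Lipschitz. The error is therefore at most $3(L+1)u+Lu\le\eps\nu$.
\end{proof}

\begin{lemma}\label{lem:simulate}
We can build in polynomial time a $\varphi$-circuit $\Psi$ with $\|\Psi(z,t)-\Phi(z,t)\|\le\eps_0\nu$ for all $(z,t)$.
\end{lemma}

\begin{proof}
We approximate $\Phi(z,0)$ and $\Phi(z,t)-\Phi(z,0)$ separately, and add the results. This takes $2+4p$ applications of Claim~\ref{clm:reference}, each with $\eps=\eps_0/(2+4p)$.

For $\Phi(z,0)$ we use the wire $\varphi(z_1)=ue_r$ and the single scalar $\sigma=\gap_r(z_2)$. When $\nu\le Ku$, coordinate $r$ of $z_2+Kue_r$ is a largest one, so
\[
\varphi(z_2+Kue_r)-Kue_r=\sigma e_r .
\]
Let $h(\sigma,u)$ be the real or the imaginary part of $f_0(u+\ii[\sigma]_{-\kappa u}^{\kappa u})$. Both choices vanish at $u=0$. By \eqref{eq:far}, they give the two nonzero components of $\Phi(z,0)$.

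For $\Phi(z,t)-\Phi(z,0)$ we treat each $i\in[p]$ in turn, using the frame wire $te_i$. The scalars are the differences $z_{l,i}-z_{l,j}$ for $l\le4$ and $j\ne i$, and they determine $z$ linearly. When $\nu\le Kt$, coordinate $i$ of $z_l+Kte_j+3Kte_i$ is the largest, and coordinate $j$ is largest among the rest. So
\[
\varphi(z_l+Kte_j+3Kte_i)-2Kte_i=(z_{l,i}-z_{l,j})\,e_i .
\]
Represent each of the four components of $\Phi(z,t)-\Phi(z,0)$ by a vector with coordinate sum zero, and let $h$ be its $i$-th coordinate. This function is tame and homogeneous, and vanishes at $t=0$. Summing the resulting wires over $i$ approximates that component.
\end{proof}

Apply Lemma~\ref{lem:points} to $\Psi$. Any colored Tverberg partition gives $(z,t)\ne(0,0)$ with $z=\Psi(z,t)$. By Lemmas~\ref{lem:simulate} and~\ref{lem:decode}, this pair gives a solution of the Tucker instance. We have proved our main hardness result.

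\begin{theorem}\label{thm:hard}
For every odd prime $p$, \tver is \ppap-hard, even for points in general position.
\end{theorem}

\section{Membership results}

We now match both lower bounds. For two parts we reverse the proof of Lemma~\ref{lem:gale}. For $p$ parts we build a directed graph by pivoting.

\subsection{Membership of \radon}

The $3n$ input points have a space of affine dependencies of dimension at least $n+1$. Parametrize an $(n+1)$-dimensional subspace linearly by $\R^{n+1}$, and let $F_i(v)$ be the median of the three entries of the dependency $v$ that belong to color $i$. The map $F:S^n\to\R^n$ is odd and is given by a circuit of linear, $\min$ and $\max$ gates. A point with $F(v)=F(-v)$ is a zero of $F$. The positive and the negative entries of that dependency form two disjoint rainbow sets whose hulls intersect. Hence we have the following.

\begin{theorem}\label{thm:radon-in}
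\radon is in \ppa.
\end{theorem}

\subsection{Membership of \tver}

We start from a configuration whose solutions are known, and replace its points by the input points one at a time.

\heading{The vectors.}
Let $n=d+1$ and $m=(p-1)n$. Number the input points $a_0,\dots,a_m$, class by class, with $a_0$ the singleton. Let $c(s)\in[n]$ be the class of $a_s$ for $s\ge1$. On the $m$-dimensional space $U=\R^n\otimes V$, let $T$ be the map that sends $a\otimes e_i$ to $a\otimes e_{i+1}$, with indices modulo $p$. Since $T$ has odd order, $\det T=1$. Put
\[
w_s=(a_s,1)\otimes e_p\quad(0\le s\le m),\qquad w'_s=\mathbf 1_{c(s)}\otimes e_p\quad(1\le s\le m),
\]
where $\mathbf 1_c$ is the $c$-th unit vector of $\R^n$.

We perturb these vectors symbolically, in the manner of \cite{EM90}. List them as $v_0=w_0,v_1,\dots,v_{2m}$, fix a basis $b_1,\dots,b_m$ of $U$, and add $\sum_l\eta_j^{\,l}b_l$ to $v_j$. Here $1\gg\eta_0\gg\eta_1\gg\cdots>0$. Any $m$ perturbed vectors $T^{i_j}v_j$ with distinct indices $j$ then have nonzero determinant, and its sign can be computed in polynomial time. To do so, go through the columns in order of decreasing $j$. Replace column $j$ by the first of the unperturbed vectors $T^{i_j}v_j,T^{i_j}b_1,\dots,T^{i_j}b_m$ that is independent of the replacements made so far. Every independent partial choice can be completed, so this finds the dominant term of the determinant. Below, all vectors are perturbed.

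Let $\pi$ range over the labelings of $a_1,\dots,a_m$ that are injective on each class. The labels of a class, followed by its missing label, form a permutation of $[p]$. Let $\sgn(\pi)$ be the product of the signs of these permutations. Moving one point to the missing label of its class changes the sign. Adding $1$ to all labels preserves it, because $p$-cycles are even.

For $0\le k\le m$, let $A_k(\pi)$ be the matrix whose $s$-th column is $T^{\pi(s)}w_s$ for $s\le k$ and $T^{\pi(s)}w'_s$ for $s>k$. We call $(k,\pi)$ \emph{covering} if $-w_0$ lies in the cone spanned by these columns. Its \emph{index} is the sign of $\sgn(\pi)\det A_k(\pi)$.

\begin{claim}\label{clm:ends}
A covering pair $(m,\pi)$ gives a solution of the instance. The covering pairs $(0,\pi)$ are those in which each class misses one prescribed, efficiently computable label, and they all have the same index.
\end{claim}

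\begin{proof}
For $k=m$, give $a_0$ the label $p$. The origin is in the convex hull of the perturbed vectors in \eqref{eq:sarkaria}. By compactness, it is also in the convex hull of the unperturbed ones.

For $k=0$, the unperturbed matrix is block diagonal and invertible, and its perturbation is negligible compared with that of $w_0$. Write $-w_0=\sum_c\mathbf 1_c\otimes y_c$. Each $y_c\in V$ has distinct coordinates, by the perturbation. It lies in the cone of $p-1$ of the vectors $e_i$ exactly when the omitted label is its smallest coordinate. A permutation of the labels acts on $V$ with determinant equal to its sign, so the index does not depend on $\pi$.
\end{proof}

\heading{The graph.}
For $1\le k\le m$ and each $\pi$, let $B$ be the $m\times(m+1)$ matrix obtained from $A_{k-1}(\pi)$ by inserting the \emph{new} column $T^{\pi(k)}w_k$ next to the \emph{old} column $T^{\pi(k)}w'_k$. By general position, the set
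\[
E(k,\pi)=\{\lambda\ge0: B\lambda=-w_0\}
\]
is empty, a segment or a ray, and exactly one coordinate vanishes at each endpoint. The nonempty sets $E(k,\pi)$ are the edges of our graph.

The kernel of $B$ is spanned by the vector $\xi$ of its maximal minors, taken with alternating signs. We normalize $\xi$ so that
\[
\xi_{\mathrm{new}}=\sgn(\pi)\det A_{k-1}(\pi),\qquad \xi_{\mathrm{old}}=-\sgn(\pi)\det A_k(\pi),
\]
and direct the edge along $\xi$. The edge leaves an endpoint at which coordinate $j$ vanishes if and only if $\xi_j>0$. Its ends are attached to vertices as follows.
\begin{enumerate}
\item[(a)] If the new coordinate vanishes, the vertex is the covering pair $(k-1,\pi)$. If the old coordinate vanishes, it is the covering pair $(k,\pi)$. For $0<k<m$, a covering pair $(k,\pi)$ thus meets the two edges $E(k,\pi)$ and $E(k+1,\pi)$. By the normalization, one enters it and the other leaves it.
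\item[(b)] Suppose that the coordinate of a point $s\ne k$ vanishes. Let $\pi'$ be obtained by moving $s$ to the missing label of its class. Then $E(k,\pi')$ has the same endpoint, and we join the two edges there. The minor that omits column $s$ is unchanged and $\sgn(\pi')=-\sgn(\pi)$. So again one edge enters and the other leaves.
\item[(c)] Suppose that $E(k,\pi)$ is a ray. Then all entries of $\xi$ have the same sign, so the columns of $B$ positively span $U$. Adding $1$ to all labels replaces $B$ by $TB$ and leaves $\xi$ unchanged. Hence all $p$ shifts of $\pi$ give rays, and we join them at one vertex at infinity. Either all $p$ edges enter this vertex or all leave it.
\end{enumerate}
So the only imbalanced vertices are the covering pairs with $k=0$ or $k=m$.

By Claim~\ref{clm:ends}, the pairs with $k=0$ correspond to the choices of one of $(p-1)!$ orderings for each of the $n$ classes. Reversing all edges if necessary, we may assume that each has one outgoing edge. Make them the leaves of a tree whose nodes at depth $l$ are the choices for the first $l$ classes. Direct the edges between depths $l-1$ and $l$ away from the root if $n-l$ is even, and toward it otherwise. The leaves are now balanced. Since $(p-1)!\equiv-1\pmod p$, every internal node other than the root is balanced modulo $p$, and the root is imbalanced.

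The graph has bounded degree. By Cramer's rule, the neighbors of a vertex are determined by signs of determinants, which we can compute. Every imbalanced vertex other than the root is a covering pair $(m,\pi)$, and so gives a solution. This proves the following.

\begin{theorem}\label{thm:in}
For every odd prime $p$, \tver is in \ppap.
\end{theorem}

By Remark~\ref{rem:general}(a), the theorem holds for all colorings with classes of size at most $p-1$. It also applies to the B\'ar\'any--Larman problem \cite{BL92} with $r=p-1$, which asks for $r$ disjoint rainbow sets with a common point, given $d+1$ classes of $r$ points. As in \cite{BMZ15}, one adds an arbitrary singleton and then discards the part that contains it.

\section{Conclusions}

We have shown that the optimal colored Tverberg theorem gives a \ppap-complete problem for every odd prime $p$, and that van Kampen's theorem gives a \ppa-complete problem. Our reductions use the fact that these theorems have no spare degrees of freedom, and we do not know how to handle versions that have some. Two questions of this kind are ``Is the B\'ar\'any--Larman problem with $p-1$ parts \ppap-hard for $p\ge5$?'' and ``Is it hard to find the partition of \cite{ZV92}, in which there are $d+1$ colors with $2p-1$ points each?''.

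Our instances use exponentially fine precision, so one may also ask ``Does hardness persist when the hulls only need to come within inverse polynomial distance of a common point?''. Finally, our gates depend on the colors, and they say nothing about the question ``Can an uncolored Tverberg partition be found in polynomial time?''.

\appendix

\section{Proof of Lemma~\ref{lem:sample}}\label{app}

Let $L$ be a Lipschitz constant of $h$ in the maximum norm. Choose a power of two $w\le1$ with $2Lw\le\eps/2$, and consider the grid $w\Z^k$. Given $\sigma\in[-K,K]^k$, take $2k+1$ samples on a diagonal:
\[
\sigma^{(j)}=\sigma+\frac{jw}{2k+1}\,(1,\dots,1),\qquad j=0,\dots,2k .
\]
Let $\eta=w/(4k+4)$, and call a sample \emph{spoiled} if one of its coordinates is within $\eta$ of $w\Z$. In any one coordinate, distinct samples are at distance at least $w/(2k+1)>2\eta$ modulo $w$. So each coordinate spoils at most one sample, and at most $k$ samples are spoiled.

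For each sample, run a binary search on every coordinate to find the grid cell that contains it. To compare a coordinate $y$ with a grid value $c$, which is an affine function of the bits found so far, use the gate $[(y-c)/\eta]_0^1$. For an unspoiled sample, every comparison returns the correct bit exactly.

Feed these bits to a Boolean circuit that evaluates $h$ at the lowest corner of the cell to within $\eps/2$. Its gates are simulated by $\min$, $\max$ and $y\mapsto1-y$, and its output bits are turned into a number by a linear combination. The corner is within $2w$ of $\sigma$, so an unspoiled sample produces a value within $\eps$ of $h(\sigma)$.

Let $\tilde h(\sigma)$ be the median of the $2k+1$ values, computed with $\min$ and $\max$ gates. At least $k+1$ of the values lie in $[h(\sigma)-\eps,h(\sigma)+\eps]$, so the median does too. All the gates used can be expressed in a linear circuit, and the total size is polynomial. \qed

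\end{document}
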